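\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\HP}{\mathbb{H}\mathrm{P}}
\newcommand{\Rp}{\mathcal{R}^+}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\x}{\times}
\newcommand{\eps}{\varepsilon}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\scal}{scal}
\numberwithin{equation}{section}

\begin{document}
\title[Twisted fundamental classes and PSC]{Twisted fundamental classes and spaces of metrics of Positive Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected manifold of dimension $n\geq5$ with fundamental group $\pi$. It has a fundamental class in the twisted connective real $K$-homology of $B\pi$ if its universal cover is spin, and in the twisted integral homology of $B\pi$ otherwise. We show that this class determines the homotopy type of the space of metrics of positive scalar curvature (pscm) on $M$. By work of Stolz, Jung and F\"uhring it was known to decide the existence of a pscm in the untwisted cases. Our result proves Stolz's conjecture on manifolds with spin universal cover, and it settles the case $\CP^2\x\CP^2$ left open by Ebert and Wiemeler.
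\end{abstract}

\maketitle

\section{Introduction}

Let $\Rp(M)$ denote the space of metrics of positive scalar curvature on a smooth closed manifold $M$. In dimension at least five the surgery theorem \cite{gl,sy} and its refinement by Chernysh (cf.\ \cite{ef}) show that the homotopy type of $\Rp(M)$ depends only on a suitable bordism class of $M$. The bordism groups in question are large, and one would like to replace them by smaller ones.

We treat two cases in parallel. In the \emph{spin case} let $BO\to K=K(\Z/2,1)\x K(\Z/2,2)$ be given by $(w_1,w_2)$, and in the \emph{oriented case} let $BO\to K=K(\Z/2,1)$ be given by $w_1$. For a CW complex $X$ and a map $u\colon X\to K$, an \emph{$(X,u)$-structure} on a manifold is a lift of its stable normal bundle to the homotopy pullback $X\x_KBO$. The resulting bordism groups $\Omega_n(X;u)$ are twisted spin resp.\ oriented bordism groups. The Atiyah-Bott-Shapiro resp.\ Thom orientation gives a map
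\[
\alpha\colon\Omega_n(X;u)\to e_n(X;u),\qquad e_n(X;u):=ko_n(X;u)\ \text{ resp. }\ H_n(X;\Z^u).
\]
Let $e_n^+(X;u)$ be the image of the classes which have a representative with a pscm.

Every closed connected manifold $M$ with fundamental group $\pi$ has, for some $u$, a $(B\pi,u)$-structure such that $M\to B\pi\x_KBO$ is $2$-connected. Here one is in the spin case if the universal cover of $M$ is spin, and in the oriented case otherwise \cite[Sec.~2]{hj}. We call such a structure \emph{$2$-connected} and $(\pi,u)$ the \emph{normal $1$-type} of $M$. The following is due to Stolz \cite{st2} in the $2$-local spin case. After inverting $2$ it was announced by Jung and proved by F\"uhring. For the $2$-local oriented case see \cite{rs}.

\begin{thm}[cf.\ \cite{fu}]\label{old}
Let $M$ be a closed manifold of dimension $n\geq5$ with a $2$-connected $(B\pi,u)$-structure, where $u$ is constant. Then $M$ admits a pscm if and only if $\alpha[M]\in e_n^+(B\pi;u)$.
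\end{thm}

This statement has two limitations. First, $u$ has to be constant. In the spin case Stolz conjectured in 1995 that $\alpha[M]=0$ implies the existence of a pscm for every $u$. Hebestreit and Joachim \cite{hj} formulated the problem in parametrised homotopy theory and proved a twisted Anderson-Brown-Peterson splitting, but the conjecture remained open. (They record the oriented analogue as folklore.) Second, the theorem only says whether $\Rp(M)$ is empty. Ebert and Wiemeler \cite{ew} showed that the non-empty spaces $\Rp(M)$ of simply connected spin $n$-manifolds, $n\geq5$, are all homotopy equivalent. They obtained the same for simply connected non-spin manifolds if $n\neq8$, and for spin manifolds with certain fundamental groups, such as free and free Abelian ones. We remove both limitations.

\begin{thm}\label{main}
Let $M_0$ and $M_1$ be closed manifolds of dimension $n\geq5$ with $2$-connected $(B\pi,u)$-structures. If $\alpha[M_0]=\alpha[M_1]$ in $e_n(B\pi;u)$, then $\Rp(M_0)$ and $\Rp(M_1)$ are homotopy equivalent.
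\end{thm}

\begin{cor}\label{exist}
Theorem \ref{old} holds for every $u$, that is, for all closed connected manifolds of dimension $n\geq5$. In particular Stolz's conjecture is true.
\end{cor}

Ebert and Wiemeler conjecture that in dimension $n\geq5$ the homotopy type of $\Rp(M)$ depends only on the normal $1$-type, provided that $\Rp(M)\neq\emptyset$ \cite[Conj.~C]{ew}. We do not prove this in general. Theorem \ref{main} gives it whenever $e_n^+(B\pi;u)=0$ (see also Remark \ref{last}), and our methods give it after taking products.

\begin{cor}\label{prod}
\begin{enumerate}
\item For $n\geq5$ the spaces $\Rp(M)$ of all closed simply connected non-spin $n$-manifolds are homotopy equivalent. This includes $M=\CP^2\x\CP^2$, as conjectured in \cite{ew}.
\item Let $M_0$ and $M_1$ be closed connected manifolds of the same dimension and normal $1$-type, both admitting a pscm. Then $\Rp(M_0\x N)\simeq\Rp(M_1\x N)$ for every closed connected manifold $N$ of dimension at least five.
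\end{enumerate}
\end{cor}

The proof of Theorem \ref{main} consists of finding geometric generators of $\ker\alpha$, and of showing that adding such a generator to a bordism class does not change the homotopy type of $\Rp$. In the $2$-local spin case we do not twist Stolz's Adams spectral sequence argument, which meets the difficulties described in \cite{hj}. Instead we lift finitely many cells at a time by means of the untwisted theorem, and extend the lift $ko$-linearly. The extension is automatically a twisted map, and a cohomology argument shows that it yields a section of the $\HP^2$-transfer. After inverting $2$ the generators are F\"uhring's $\sP$-manifolds. We cut them into pieces each of which is a Gromov-Lawson handle in one of the two directions.\bigskip

\noindent\textbf{Overview.} In section \ref{gen} we determine generators of $\ker\alpha$. Together with the bordism theorem this already proves Corollary \ref{exist}. In section \ref{psc} we introduce \emph{neutral} cobordisms, a weakening of the stable metrics of Ebert and Randal-Williams \cite{erw} and of the admissible splittings of \cite{ew}, and we show that all generators are neutral.

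\section{A twisted Variation of Stolz's Splitting}\label{gen}

We put $G=PSp(3)$ and $G'=P(Sp(2)\x Sp(1))$, so that $\HP^2=G/G'$. The group $\Z/2$ always acts on complex projective spaces by conjugation. There are closed spin manifolds $R_i$, $i\geq2$, of dimension $4i$ with vanishing $\hat A$-genus such that
\[
\Omega_*^{Spin}[\tfrac12]=\Z[\tfrac12][K3,R_2,R_3,\ldots],\qquad \Omega_*^{SO}[\tfrac12]=\Z[\tfrac12][\CP^2,R_2,R_3,\ldots]
\]
(cf.\ \cite[Sec.~4]{ks}). Every class in the kernel of $\Omega^{Spin}_*\to ko_*$ is represented by an $\HP^2$-bundle with structure group $G'$; this is the third step in the proof of \cite[Thm.~A]{ew}. So we may take each $R_i$ to be the connected total space of such a bundle.

The next definition is an open version of the $\sP$-manifolds of \cite{fu}.

\begin{dfn}\label{pstr}
Let $\sP=\{P_1,\ldots,P_l\}$ be a family of closed connected manifolds, and put $P_I=\prod_{i\in I}P_i$. A \emph{$\sP$-structure} on a closed manifold $M$ consists of the following.
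\begin{itemize}
\item Open sets $U_1,\ldots,U_l$ and diffeomorphisms $U_I:=\bigcap_{i\in I}U_i\cong P_I\x V_I$ for $I\neq\emptyset$. For $J\subset I$ the inclusion $U_I\subset U_J$ is the product of the identity of $P_J$ and an open embedding $P_{I-J}\x V_I\to V_J$.
\item A smooth partition of unity $\rho_1,\ldots,\rho_l$ subordinate to the $U_i$, such that each $\rho_i$ is constant along the $P_j$-fibres of $U_j$ for all $j$.
\end{itemize}
\end{dfn}

\begin{thm}\label{gens}
Let $u\colon X\to K$ be arbitrary, and consider the kernel of $\alpha\colon\Omega_n(X;u)\to e_n(X;u)$.
\begin{enumerate}
\item In the spin case it is $2$-locally generated by total spaces of $\HP^2$-bundles with structure group $G'$.
\item In the oriented case it is $2$-locally generated by total spaces of $\CP^{2m}$-bundles, $m\geq1$, with structure group $\Z/2$.
\item In both cases it is generated after inverting $2$ by manifolds which admit a $\sP$-structure, where $\sP$ is a finite subfamily of $\{\CP^2,R_2,R_3,\ldots\}$.
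\end{enumerate}
\end{thm}

We start with (1). Until the end of its proof all spectra are localized at $2$ and cohomology has coefficients in $\Z/2$. Let $\cA$ be the Steenrod algebra and $\cA(1)$ the subalgebra generated by $Sq^1$ and $Sq^2$.

A local system of spectra $E$ on $K$ defines groups $E_n(X;u)=\pi_n\operatorname{hocolim}_Xu^*E$. A map of local systems is an equivalence if it is one over the base point. The Thom spectra of the fibres of $BO\to K$ form a local system $MSpin_K$ of free $MSpin$-modules of rank one, which represents $\Omega_*(X;u)$. The orientation $a\colon MSpin\to ko$ is a map of $E_\infty$ rings \cite{jo}, and $\alpha$ is induced by
\[
a_K\colon MSpin_K\to ko_K:=ko\wedge_{MSpin}MSpin_K .
\]
For the comparison with the operator theoretic model see \cite[App.~C]{hj} and \cite{hs}. We need two known results.

\begin{itemize}
\item[(a)] \cite[Sec.~5]{hj} There is an equivalence $(a_K,p)\colon MSpin_K\to ko_K\vee F$. Here $F$ is a wedge of finite type, whose summands are fibrewise connective covers $ko_K\langle m\rangle$ with $m\equiv0,2\bmod8$ and constant systems $\Sigma^jH\Z/2$.
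\item[(b)] \cite{st1,st2} Let $t\colon\Sigma^8BG_+\to MSpin$ be the Pontryagin-Thom map of the universal $\HP^2$-bundle, and let $T\colon MSpin\wedge\Sigma^8BG_+\to MSpin$ be its $MSpin$-linear extension. Then $a\circ t$ is null. For every space $X$ the image of $T_*$ in $MSpin_*(X)$ is the kernel of $a_*$.
\end{itemize}

Since $\chi(G/G')=3$, the Becker-Gottlieb transfer shows that $\Sigma^\infty BG'_+\to\Sigma^\infty BG_+$ has a section. Hence (b) remains true with $G'$ in place of $G$, and we use it in this form. The module structure of $MSpin_K$ and the map $t$ define
\[
T_K\colon MSpin_K\wedge\Sigma^8BG'_+\to MSpin_K .
\]
It induces the map $\Omega_{n-8}(X\x BG';u)\to\Omega_n(X;u)$ which passes to the total space of the $\HP^2$-bundle. As $a_K$ is $MSpin$-linear and $a\circ t$ is null, $a_K\circ T_K$ is null.

\begin{lem}\label{free}
There is an equivalence $F\simeq ko_K\wedge Z$, where $Z$ is a wedge of finite type of finite spectra, each of which has cyclic cohomology over $\cA(1)$.
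\end{lem}

\begin{proof}
Each summand of $F$ has the form $Y\wedge_{ko}ko_K$ with $Y=ko\langle m\rangle$ or $Y=\Sigma^jH\Z/2$. For the latter note that the space of self-equivalences of $H\Z/2$ is contractible, so that every local system with this fibre is constant. Up to a shift, $H^*Y=\cA\otimes_{\cA(1)}C$, where $C$ is $\Z/2$, $\cA(1)/\cA(1)Sq^3$ or $\cA(1)$ \cite{stong}.

Suppose that $Z_Y\to Y$ is a map from a finite spectrum with cohomology $C$, which is non-zero on the bottom class. Then $H^*(ko\wedge Z_Y)\cong\cA\otimes_{\cA(1)}C$, and the $ko$-linear extension $ko\wedge Z_Y\to Y$ sends generator to generator in cohomology. So it is an equivalence of $ko$-modules, and it suffices to find $Z_Y$.

For $C=\Z/2$ take a sphere. For $C=\cA(1)$ take one of the complexes of Davis and Mahowald \cite{dm}. In the remaining case let $x\in H^mY$ be the generator, and give $Y$ a minimal cell structure. It has one cell in each of the dimensions $m,\ldots,m+3$, dual to $x$, $Sq^1x$, $Sq^2x$, $Sq^2Sq^1x$. Let $Z_Y$ consist of these cells and one $(m+4)$-cell on which the class $Sq^2Sq^2x\neq0$ does not vanish.
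\end{proof}

Let $\iota\colon Z\to ko\wedge Z$ be induced by the unit.

\begin{lem}\label{rigid}
Every map of spectra $\varphi\colon ko\wedge Z\to ko\wedge Z$ with $\varphi\circ\iota\simeq\iota$ is an equivalence.
\end{lem}

\begin{proof}
For each summand $Z_Y$, both $H^*(ko\wedge Z_Y)$ and $H^*Z_Y$ are generated over $\cA$ by their bottom class. Hence $\iota^*$ becomes an isomorphism after applying $\Z/2\otimes_\cA-$. Therefore $\varphi^*$ induces the identity on the $\cA$-indecomposables of $H^*(ko\wedge Z)$. So $\varphi^*$ is surjective, and it is bijective because $ko\wedge Z$ has finite type.
\end{proof}

\begin{prop}\label{sect}
The map of local systems $p\circ T_K\colon MSpin_K\wedge\Sigma^8BG'_+\to F$ has a section.
\end{prop}

\begin{proof}
Put $Z'=(S^0\vee Z)\wedge\Sigma^8BG'_+$. By (a) and Lemma \ref{free} we may regard $p\circ T_K$ as a map $\tau\colon ko_K\wedge Z'\to ko_K\wedge Z$. We do not claim that $\tau$ is $ko$-linear. Let $\tau_0\colon ko\wedge Z'\to ko\wedge Z$ be its restriction to the base point.

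By (b), $\tau_0$ induces a surjection on the homology of every space, and so on that of every finite spectrum. Applying this to the Spanier-Whitehead duals of the summands of $Z$, we obtain $f\colon Z\to ko\wedge Z'$ with $\tau_0\circ f\simeq\iota$. The $ko$-module structure of $ko_K$ gives a map of local systems
\[
\sigma\colon ko_K\wedge Z\xrightarrow{1\wedge f}ko_K\wedge ko\wedge Z'\longrightarrow ko_K\wedge Z'.
\]
Over the base point we have $\sigma_0\circ\iota\simeq f$, hence $\tau_0\circ\sigma_0\circ\iota\simeq\iota$. By Lemma \ref{rigid}, $\tau\circ\sigma$ is an equivalence, and $\sigma\circ(\tau\circ\sigma)^{-1}$ is a section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gens}]
(1) Let $x\in\ker\alpha$. By Proposition \ref{sect} there is $y$ with $p(x)=p(T_Ky)$. Both $p$ and $a_K$ annihilate $x-T_Ky$, so $x=T_Ky$ by (a).

(2) We follow the idea sketched in \cite{rs}; the generators are those used in \cite{gl,ew}. Again we work $2$-locally. If $\lambda$ is the line bundle classified by $u$, then $\Omega_*(X;u)=\pi_*(MSO\wedge X^{\lambda-1})$. Since $MSO$ is a wedge of Eilenberg-MacLane spectra, the spectral sequence
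\[
E^2_{p,q}=H_p(X;\Omega_q^{SO}\otimes\Z^u)\Longrightarrow\Omega_{p+q}(X;u)
\]
collapses. Its edge map is $\alpha$. So it suffices to represent generators of $E^2_{p,q}$, $q>0$, by bundles of the stated kind which map to the $p$-skeleton $X^p$. Such a manifold defines a cellular $p$-cycle by its transverse inverse images over the centres of the $p$-cells.

The products $P$ of spaces $\CP^{2m}$ form a basis of $\Omega_q^{SO}$ modulo torsion, because the matrix of their Pontryagin numbers $s_I$ is triangular with odd diagonal entries \cite[\S16]{ms}. By the collapse, $H_p(X;\Z^u)$ is generated by classes $z$ of $(X,u)$-manifolds $B\to X^p$. The product $P\x B$ represents $z\otimes[P]$.

For the torsion we use the following results of Wall \cite{wall}. For $a$ odd and $m\geq1$ let $D=S^a\x_{\Z/2}\CP^{2m}$ be a Dold manifold. It is orientable, and a reflection of $S^a$ induces an orientation reversing involution $r$ of $D$. Let $\mathfrak W$ be the algebra of unoriented bordism classes of manifolds whose $w_1$ is induced by a map to $S^1$. It is generated by orientable manifolds and mapping tori of pairs $(D,r)$. The torsion of $\Omega^{SO}_*$ has exponent two, and it is the image of the map $\partial\colon\mathfrak W\to\Omega^{SO}_*$ which takes a regular fibre of the map to $S^1$.

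The map $\partial$ vanishes on orientable manifolds. It sends the product of the mapping torus of $(D,r)$ and a manifold $N$ to $P=D\x_r\widetilde N$, where $\widetilde N$ is the orientation cover. So the torsion has a basis consisting of such manifolds $P$. On each of them $r$ induces an orientation reversing involution. Represent $z\in H_p(X;\Z/2)$ by a closed manifold $f\colon B\to X^p$, and let $\widetilde B$ be the double cover with class $w_1(B)+f^*u$. Then $P\x_r\widetilde B$ is an $(X,u)$-manifold which represents $z\otimes[P]$. It is a $\CP^{2m}$-bundle with structure group $\Z/2$ over $(S^a\x\widetilde N\x\widetilde B)/(\Z/2)^3$.

(3) Invert $2$, and suppose first that $u$ is constant. By \cite[Sec.~2]{fu}, $\ker\alpha$ is generated by closed $\sP$-manifolds, where $\sP$ is a finite subfamily of $\{R_2,R_3,\ldots\}$ resp.\ $\{\CP^2,R_2,\ldots\}$. Such a manifold is covered by the interiors $U_i$ of compact codimension zero submanifolds $A_i$, with product decompositions as in Definition \ref{pstr}. The $A_i$ have collars whose level sets are unions of $P_j$-fibres in each $A_j$ (see the proof of excision in loc.\ cit.). Cut-off functions of the collar parameters, divided by their sum, are the required $\rho_i$.

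In general let $X'$ be the homotopy fibre of $u$, and let $E$ be the fibre of the map of local systems which induces $\alpha$. Consider the spectral sequence $H_p(K;E_q(X'))\Rightarrow E_{p+q}(X;u)$. The homotopy groups of $K$ are finite $2$-groups, so it is concentrated in $p=0$. Hence $E_n(X')\to E_n(X;u)$ is onto. Thus the untwisted kernel for $X'$ maps onto the kernel for $(X,u)$, and this map does not change the underlying manifolds.
\end{proof}

\section{Positive Scalar Curvature}\label{psc}

We fix $n\geq5$. All metrics and connections are products near boundaries. For a pscm $h$ on $\partial W$, let $\Rp(W)_h$ be the space of pscm on $W$ with boundary value $h$. We write $g_\circ$ for the unit round metric on a sphere, and
\[
g^r_\tor=ds^2+\omega(s)^2g_\circ,\qquad 0\leq s\leq R,
\]
for the torpedo metric of radius one on $D^r$. Here $\omega$ is concave, equals $\sin s$ near $0$, and equals $1$ near $[R,\infty)$. This metric has non-negative curvature, and it is a pscm for $r\geq3$. For $r\leq1$ it is an interval resp.\ a point. We use three known facts.

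\begin{itemize}
\item[(F1)] \cite[Thm.~1.1]{ef} The restriction $\Rp(W)\to\Rp(\partial W)$ is a Serre fibration.
\item[(F2)] \cite[Thm.~1.6]{ef} Let $C\x D^r\subset W$, $r\geq3$, be a tubular neighborhood of a neat compact submanifold $C$. Let $g_C+g^r_\tor$ be a pscm which agrees with $h$ on $\partial C\x D^r$. Then the metrics which equal $g_C+g_\tor^r$ on $C\x D^r$ form a weakly equivalent subspace of $\Rp(W)_h$.
\item[(F3)] \cite[Sec.~2]{erw} Let $W'$ be a compact manifold with two faces which meet in a corner. Fix pscm on the faces which agree on the corner, and let $h$ be their union. The space of pscm on $W'$ which are the corresponding products near the faces is weakly equivalent to $\Rp(W)_h$, where $W$ arises by rounding the corner.
\end{itemize}

Let $\xi\colon B\to BO$ be a fibration such that $B$ receives a $2$-connected map from a finite complex. A $\xi$-manifold $W$ is \emph{relatively $2$-connected} if $W\to B$ is $2$-connected. For closed manifolds the next lemma is \cite[Thm.~1.5]{ef}.

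\begin{lem}\label{cob}
Every compact $n$-dimensional $\xi$-manifold $W$ is bordant, relative to its boundary, to a relatively $2$-connected $W'$. For $h\in\Rp(\partial W)$, the weak homotopy type $\langle W,h\rangle$ of $\Rp(W')_h$ does not depend on the choice of $W'$.
\end{lem}

\begin{proof}
The first claim follows by surgery below the middle dimension. Let $X$ be a bordism between two choices $W'$ and $W''$. After surgeries in its interior, $(X,W')$ is $2$-connected and both ends have the same fundamental group as $X$ \cite[App.~B]{hj}. By handle trading \cite{wall2}, $X$ is built from $W'$ by handles of index $3,\ldots,n-1$.

By (F2), the surgeries belonging to handles of index $3,\ldots,n-2$ do not change the weak homotopy type. The level below the $(n-1)$-handles arises from $W''$ by surgeries on null-homotopic circles. So it is a connected sum of $W''$ with $S^{n-2}$-bundles over $S^2$. If one of these is non-trivial, then $w_2$ is non-zero on $\pi_2(B)$, and hence on $\pi_2(W'')$. In that case the sum with the non-trivial bundle is diffeomorphic to the sum with the trivial one. So this level also arises from $W''$ by surgeries on trivial $(n-3)$-spheres, which belong to handles of index $n-2$.
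\end{proof}

\begin{dfn}
Let $V$ be an $n$-dimensional cobordism from $N_0$ to $N_1$, and let $h_i\in\Rp(N_i)$. We call $V$ \emph{neutral} with respect to $h_0$ and $h_1$ if
\[
\langle V\cup W,h_0\rangle=\langle W,h_1\rangle
\]
for every compact $W$ with $\partial W=N_1$, every $\xi$, and every $\xi$-structure on $V\cup W$. A closed manifold is regarded as a cobordism from $\emptyset$ to $\emptyset$.
\end{dfn}

No metric on $V$ is involved in this definition. Composites of neutral cobordisms are neutral. By (F1), neutrality depends only on the isotopy classes of the $h_i$, and a cylinder between isotopic metrics is neutral.

The reverse $V^{op}$ of a neutral cobordism is neutral as well. Indeed, a $\xi$-structure on $V^{op}$ extends over $V\x[0,1]$, which is a bordism from the double $V\cup V^{op}$ to $N_0\x[0,1]$. Hence for $\partial W=N_0$ we get
\[
\langle W,h_0\rangle=\langle V\cup V^{op}\cup W,h_0\rangle=\langle V^{op}\cup W,h_1\rangle .
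\]

Our geometric result is the following.

\begin{thm}\label{neutral}
The following closed $n$-manifolds are neutral.
\begin{enumerate}
\item Total spaces of $\HP^2$-bundles with structure group $G'$, and of $\CP^m$-bundles, $m\geq3$, with structure group $\Z/2$.
\item Manifolds with a $\sP$-structure such that each $P_i$ admits a pscm and each non-empty $V_i$ has dimension at least five.
\item Total spaces of $\CP^2$-bundles with structure group $\Z/2$.
\end{enumerate}
\end{thm}

Part (1) is the combination of Theorems 2.6 and 3.1 of \cite{ew}. Before proving the other two parts we deduce the results of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
The classes of neutral manifolds form a subgroup of $\Omega_n(B\pi;u)$. We claim that it contains $\ker\alpha$. This can be checked at $2$ and after inverting $2$. At $2$ it follows from Theorems \ref{gens} and \ref{neutral}.

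After inverting $2$, let $M$ be a component of a manifold as in Theorem \ref{gens}(3). If Theorem \ref{neutral}(2) does not apply to $M$, then $U_i\neq\emptyset$ and $\dim V_i\leq4$ for some $i$. For $j\neq i$ we have $\dim P_j\geq4$. So $V_{\{i,j\}}$ is discrete, and $U_i\cap U_j$ is empty or equal to $M$. Since $M$ is connected, in any case $M=U_i=P_i\x V_i$. This is a bundle as in (1) or (3), and the claim follows.

Consequently $[M_1]=[E]+[M_0]$ with $E$ neutral. By Lemma \ref{cob}, $\Rp(M_1)$ has the weak homotopy type $\langle E\sqcup M_0\rangle=\langle M_0\rangle$ of $\Rp(M_0)$. Both spaces have the homotopy type of CW complexes.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{exist} and \ref{prod}]
Suppose $\alpha[M]=\alpha[N]$, where $N$ carries a pscm. Surgeries of codimension at least three make $N$ relatively $2$-connected, and they preserve the existence of a pscm. Now Theorem \ref{main} gives Corollary \ref{exist}. Corollary \ref{prod}(1) holds because $H_n(pt)=0$. For (2), the manifolds $M_0\x N$ and $M_1\x N$ are relatively $2$-connected for a common $\xi$. Both are neutral by Theorem \ref{neutral}(2) with $\sP=\{M_i\}$, so the difference of their classes is represented by a neutral manifold.
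\end{proof}

The proof of Theorem \ref{neutral} is based on handles of the following kind.

\begin{dfn}\label{adm}
Let $E$ be a compact manifold of dimension $n-k$, $k\geq0$, and let $g$ be a pscm on $E$ with boundary value $\partial g$. We call $g$ \emph{attachable} if the following holds for every compact $U$ with $\partial U=\partial E\x S^{k-1}$ and every $h\in\Rp(U)_{\partial g+g_\circ}$. The cobordism from $U\cup(E\x S^{k-1})$ to $U\cup(\partial E\x D^k)$, obtained by attaching $E\x D^k$, is neutral with respect to
\[
h_0=h\cup(g+g_\circ)\quad\text{and}\quad h_1=h\cup(\partial g+g^k_\tor).
\]
\end{dfn}

\begin{lem}\label{handle}
\begin{enumerate}
\item Attachability depends only on the path component of $g$ in $\Rp(E)$.
\item If $P$ is closed and $r\geq3$, then every pscm $g_P+g_\tor^r$ on $P\x D^r$ is attachable.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By (F1), a path of metrics $g$ is accompanied by a path of metrics $h$ starting at any given one. This gives isotopies of $h_0$ and $h_1$.

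(2) Let $V$ be the cobordism. We may assume that $W$ is relatively $2$-connected. Then so is $V\cup W$, which up to homotopy arises from $W$ by attaching cells of dimension at least $r$. Apply (F2) to the core $P\x D^k\subset V\cup W$ with the metric $g_P+g^k_\tor$. It shows that $\Rp(V\cup W)_{h_0}$ is weakly equivalent to the space of pscm on the complement of the open tube, with the prescribed metrics on its faces $U$ and $\partial E\x D^k$. Rounding the corner of this complement gives $W$. By (F3) this space is weakly equivalent to $\Rp(W)_{h_1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neutral}(2)]
Let $M$ be the manifold, and choose pscm $g_i$ on the $P_i$.

\textbf{A fibrewise Morse function.} By Sard's theorem there are $0<c_i<1/l$ such that $(c_i)_{i\in I}$ is a regular value of $(\rho_i)_{i\in I}$ for all $I$. By compactness there is $\delta>0$ such that, at every point, the $d\rho_i$ with $|\rho_i-c_i|\leq\delta$ are linearly independent. Let $\phi$ be a smooth function with $\phi'>0$ on $(-\delta,\delta)$ and $\phi'=0$ elsewhere. Put
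\[
f=\sum_i\phi(\rho_i-c_i).
\]
A point is critical for $f$ if and only if $|\rho_i-c_i|\geq\delta$ for all $i$. So the critical set is a union of compact sets $C_J$, $J\neq\emptyset$, which lie in the pairwise disjoint open sets
\[
O_J=\{\rho_i>c_i\text{ for }i\in J,\ \rho_i<c_i\text{ for }i\notin J\}.
\]
Choose $\beta_J\colon M\to[0,1]$, a smooth function of $\rho_1,\ldots,\rho_l$, which is supported in $O_J$ and equals $1$ near $C_J$. For $j=\min J$, the set $O_J\subset U_j$ is a union of $P_j$-fibres, and on it $f$ is pulled back from an open subset of $V_j$. Perturb $f$ as a function on this subset so that it becomes a Morse function. We do this on a compact part of the interior of $\{\beta_J=1\}$, and we make all critical values distinct.

Next replace $\rho_i$ by $\rho_i\,(1-\sum_{\min J\neq i}\beta_J)$. The sum of these functions is positive, and we divide by it. This gives a new $\sP$-structure. Let $L_i$ be the support of the new $\rho_i$. Near $L_i$, the function $f$ is constant along the $P_i$-fibres. Its critical set consists of finitely many fibres $P_j\x\{z\}$, near each of which $\rho_j=1$.

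\textbf{Metrics on hypersurfaces.} Call a closed hypersurface \emph{basic} if near each $L_i$ it is a union of $P_i$-fibres. Call a metric on $M$, or on a basic hypersurface, \emph{adapted} if near each $L_i$ it is the product of $g_i$ and a metric on the base. Adapted metrics form a convex set, and they restrict to adapted metrics on basic hypersurfaces.

Let $x\in M$ and $I=\{i\mid x\in L_i\}$. Each $L_j\cap U_i$ is a union of $P_i$-fibres. Hence the $P_I$-fibre through $x$ has a neighborhood $P_I\x D$, with $D$ a disc, which misses $L_j$ for all $j\notin I$. Gluing product metrics on finitely many such sets, by means of bump functions on the discs, we obtain an adapted metric on $M$.

On a small set $P_I\x D$ an adapted metric has the form $g=\sum_{i\in I}g_i+h$, and the $\rho_i$ are functions on $D$. As in the collapsing construction of Cheeger and Gromov \cite{cg} we put
\[
g^\eps=\sum_{i\in I}\eps^{2\rho_i}g_i+h .
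\]
These local definitions agree. For $\eps\to0$ the formula for multiply warped products gives
\[
\scal(g^\eps)=\sum_{i\in I}\eps^{-2\rho_i}\scal(g_i)+O(|\log\eps|^2).
\]
At each point some $\rho_i$ is at least $1/l$, so $g^\eps$ is a pscm for small $\eps$. The same holds on basic hypersurfaces, uniformly in compact families. Thus every basic hypersurface carries a \emph{canonical} isotopy class of pscm, which is independent of the adapted metric. It is preserved by isotopies through basic hypersurfaces.

\textbf{Crossing a critical level.} The regular levels of $f$ are basic. It suffices to show that $f^{-1}[c-\tau,c+\tau]$ is neutral with respect to the canonical classes, for each critical value $c$ and small $\tau$. The rest of $M$ consists of neutral cylinders.

Choose a Morse chart $P_j\x D$ on which $\rho_j=1$ and $f=c-|x|^2+|y|^2$, where $x\in\mathbb R^k$ and $y\in\mathbb R^m$. Since $k+m\geq5$, and since we may reverse the cobordism, we can assume $m\geq3$. Let $\beta$ be a radial bump function on $D$ which equals $1$ near the origin. For small $\tau$ the hypersurfaces $N_\pm=\{f=c\pm\tau\beta\}$ are isotopic to $f^{-1}(c\pm\tau)$ through basic hypersurfaces: interpolate linearly between $\beta$ and $1$.

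The hypersurfaces $N_\pm$ agree outside the chart. Inside it, $N_+$ arises from $N_-$ by replacing $P_j\x D^m\x S^{k-1}$ with $P_j\x S^{m-1}\x D^k$, and our cobordism is the trace of this operation. No $L_i$ with $i\neq j$ meets the chart. So there are adapted metrics on $N_\pm$ which equal $g_j+g^m_\tor+g_\circ$ resp.\ $g_j+g_\circ+g^k_\tor$ on these two pieces and agree elsewhere. The associated metrics $g^\eps$ are related as in Definition \ref{adm}, with the metric $\eps^2g_j+g^m_\tor$ on $E=P_j\x D^m$. Lemma \ref{handle}(2) completes the proof.
\end{proof}

We turn to part (3). It is needed because the base of a $\CP^2$-bundle may have dimension less than five, in which case the last argument breaks down. We therefore split the fibre into two disc bundles.

A \emph{cap} is one of the following disc bundles $Q$, with boundary $Y$, pscm $g_Q$ and a group $\Gamma$ of isometries.
\begin{itemize}
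\item The disc $D^r$, $r\geq3$, with $g^r_\tor$ and $\Gamma\subset O(r)$.
\item The Hopf disc bundle $Q_0=S^3\x_{S^1}D^2$ over $S^2$, with $\Gamma=\Z/2$ acting by conjugation and the connection metric $\frac14g_\circ\oplus_\theta g^2_\tor$. Here $\theta$ is the standard connection.
\end{itemize}
If $g$ is an $S^1$-invariant metric on a manifold and $f$ is the length of the Killing field, then O'Neill's formula for the bundle associated with $S^3\to S^2$ reads
\begin{equation}\label{oneill}
\scal(a^2g_\circ\oplus_\theta g)=\frac2{a^2}+\scal(g)-\frac{f^2}{8a^4}.
\end{equation}
So the metric on $Q_0$ is indeed a pscm. Its boundary is the unit round $S^3$, and $\CP^2=Q_0\cup_{S^3}D^4$ equivariantly for $\Z/2$. For each cap we write $g_Q=ds^2+g_Y(s)$, where $g_Y(s)=g_Y$ for $s\geq R$.

Let $C$ be a compact manifold with a principal $\Gamma$-bundle, and let $Q_C$ and $Y_C$ be the associated bundles. A metric and a connection on $C$ define connection metrics on $Y_C$ and $Q_{\partial C}$, with fibres $\eps^2g_Y$ and $\eps^2g_Q$. They fit together along $Y_{\partial C}$, and we call them \emph{thin}. By O'Neill's formula they are pscm for small $\eps$, uniformly in compact families. Since the choices form a convex set, any two of them give isotopic pscm for small $\eps$. The isotopy is constant where the choices agree.

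Let $D_+^{m+1}$ be the half disc, with flat face $D^m$ and round face $S^m_+$. A metric on it which is a product near both faces defines thin metrics on
\[
E_m(Q):=(Y\x D_+^{m+1})\cup(Q\x D^m).
\]
This manifold is $Q\x D^m$ with its corner rounded. We say that $Q$ is \emph{$m$-attachable} if these metrics are attachable for small $\eps$.

\begin{lem}\label{half}
Let $C$ have dimension $n-\dim Q$, let $\partial C=\partial_0C\sqcup\partial_1C$, and fix a $\Gamma$-bundle, a metric and a connection on $C$. Assume that $C$ is built from a collar of $\partial_0C$ by handles $D^i\x D^m$, for each of which $Q$ is $m$-attachable. Then the following holds for small $\eps$ and every compact $U$ with a pscm whose boundary is $Y_{\partial_0C}$ with the thin metric. The cobordism
\[
\text{from}\quad U\cup Q_{\partial_0C}\quad\text{to}\quad U\cup Y_C\cup Q_{\partial_1C}
\]
obtained by attaching $Q_C$ is neutral with respect to the metric of $U$ and the thin metrics.
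\end{lem}

\begin{proof}
For the collar we get a neutral cylinder. By induction it suffices to pass from a submanifold $C'$ to $C''=C'\cup(D^i\x D^m)$. The attaching sphere has a neighborhood $S^{i-1}\x D_+^{m+1}$ in $C'$. Replacing it with $D^i\x S^m_+$ gives $C''$, up to diffeomorphism. Trivialize the bundle over the handle. On these two pieces use the trivial connection and product metrics, with $g_\circ$ on $S^{i-1}$ and $g^i_\tor$ on $D^i$, and use the same choices for $C'$ and $C''$ elsewhere.

In the total spaces, $S^{i-1}\x E_m(Q)$ is then replaced by $D^i\x\partial E_m(Q)$, with metrics as in Definition \ref{adm}. The cobordism attaches $D^i\x D^m\x Q\cong D^i\x E_m(Q)$, so it is neutral. Only finitely many changes of metrics and connections occur, all of them away from $\partial_0C$. Hence the bound on $\eps$ does not depend on $U$.
\end{proof}

The deformation in the next proof is related to Walsh's boot metrics \cite{walsh}.

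\begin{lem}\label{boot}
The cap $D^r$ is $m$-attachable for all $m\geq0$. The cap $Q_0$ is $m$-attachable for all $m\geq1$.
\end{lem}

\begin{proof}
Realize $g_\tor^{m+1}$ as a convex hypersurface of revolution in $\mathbb R^{m+2}$, and let $f_0$ be a linear coordinate orthogonal to the axis. Let $h$ be the induced metric on the half $D_+^{m+1}=\{f_0\geq0\}$. Then $f_0$ is concave on this half, $|\nabla f_0|\leq1$, and
\[
g^{r+m}_\tor=h+f_0^2\,g_{S^{r-1}}\qquad\text{for all }r\geq2 .
\]
Let $s$ be the distance to the flat face. This face is totally geodesic and $h$ has non-negative curvature, so $\Delta s\leq0$ near the face. We have $h=ds^2+h_s$ there, with $h_s$ even in $s$.

First we show that for small $\eps$ the thin metric on $E_m(Q)$ lies in the path component of
\begin{equation}\label{collapse}
h+\eps^2g_Y(s/\eps).
\end{equation}
By means of a cut-off function of $s$, deform $h_s$ linearly into a family which is constant for small $s$. All metrics $\tilde h$ which occur are even in $s$, and they are products near the round face. The scalar curvature of $\tilde h+\eps^2g_Y(s/\eps)$ is
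\[
\eps^{-2}\scal(g_Q)+\scal(\tilde h)-2H H',
\]
where $H$ and $H'$ are the mean curvatures of the levels of $s$ in the two factors. We have $H=O(s)$ and $H'=O(1/s)$, and $H'=0$ for $s\geq\eps R$. So all these metrics are pscm for small $\eps$. The last one is a thin metric, up to the length of a collar.

Now put $f_1=\eps\omega(s/\eps)$ and $f_\lambda=(1-\lambda)f_0+\lambda f_1$ for $0\leq\lambda\leq1$. These functions extend to smooth odd functions on the double, and their gradients have length one along the flat face. Hence $g_\lambda=h+f_\lambda^2g_{S^{r-1}}$ is a smooth metric on $D^{r+m}$, and it is a product near the boundary. We have $0\leq f_\lambda\leq1$, $|\nabla f_\lambda|\leq1$ and $\Delta f_\lambda\leq0$. Therefore all three terms in
\[
\scal(g_\lambda)=\scal(h)+(r-1)(r-2)\frac{1-|\nabla f_\lambda|^2}{f_\lambda^2}+2(r-1)\frac{-\Delta f_\lambda}{f_\lambda}
\]
are non-negative.

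Let $Q=D^r$ with $r\geq3$. Then $g_1$ is the pscm \eqref{collapse}. Each of the two numerators is at least $1-\lambda$ times its value at $\lambda=0$. Moreover $f_\lambda\leq cf_0$ for some constant $c\geq1$. Thus $\scal(g_\lambda)\geq(1-\lambda)c^{-2}\scal(g_0)>0$ for $\lambda<1$. So the thin metric lies in the path component of $g_0=g_\tor^{r+m}$, and it is attachable by Lemma \ref{handle}.

Let $Q=Q_0$, and take $r=2$. Then $E_m(Q_0)=S^3\x_{S^1}D^{2+m}$, and \eqref{collapse} equals $a^2g_\circ\oplus_\theta g_1$ with $a=\eps/2$. By \eqref{oneill}, $a^2g_\circ\oplus_\theta g_\lambda$ is a pscm as long as $f_\lambda<4a$. Since $f_1\leq\eps$, we may increase $a$ to $1/2$. Then we let $\lambda$ go from $1$ to $0$, and finally we shrink the fibres. This is a path of pscm which ends at
\[
g=\tfrac14g_\circ\oplus_\theta\delta^2g^{2+m}_\tor ,
\]
with $\delta$ as small as we like. If $m\geq1$, then $D^{2+m}$ is a cap, and by the first part Lemma \ref{half} applies to it for every $C$. Take $C=S^2\x D^k$ with $k=n-4-m$ and $\partial_0C=\partial C$, the metric $\frac14g_\circ+g^k_\tor$, and the connection pulled back from $S^2$. The conclusion of that lemma says precisely that $g$ is attachable for small $\delta$. Now apply Lemma \ref{handle}(1).
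\end{proof}

\begin{proof}[Proof of Theorem \ref{neutral}(3)]
We may assume that the base $B$ is connected. It has dimension $n-4\geq1$, so it is the union of a disc and its complement. Neither piece has a closed component. Choose a metric on $B$ which is a product near the common boundary, and let $C$ be one of the pieces.

The manifold $C$ is built from $\emptyset$ by handles $D^i\x D^m$ with $m\geq1$. By Lemmas \ref{half} and \ref{boot}, $(Q_0)_C$ is a neutral cobordism from $\emptyset$ to
\[
N=S^3_C\cup(Q_0)_{\partial C}.
\]
Apply the same lemmas to the cap $D^4$, with $\partial_0C=\partial C$ and $U=(Q_0)_{\partial C}$. They show that attaching $D^4_C$ gives a neutral cobordism from $\CP^2_{\partial C}$ to $N$. In both cases $N$ carries the same thin metric. The composite of the first cobordism with the reverse of the second is $\CP^2_C$. So this is a neutral cobordism from $\emptyset$ to $\CP^2_{\partial C}$, with respect to the thin metric. Composing it for one piece with its reverse for the other piece shows that $\CP^2_B$ is neutral.
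\end{proof}

\begin{rem}\label{last}
By Theorem \ref{main}, the homotopy types of the non-empty spaces $\Rp(M)$ with normal $1$-type $(\pi,u)$ are indexed by a quotient set of $e_n^+(B\pi;u)$. Two recent preprints, on which nothing above depends, restrict this group.

By \cite{oai} and \cite[Thm.~1.1]{mwxyz} it is a torsion group if $M$ is orientable. For such $M$ there are then only finitely many homotopy types if $e_n(B\pi;u)$ is finitely generated, and the conjecture of Ebert and Wiemeler holds if $e_n(B\pi;u)$ is torsion-free.

If $M$ is spin and $B\pi$ has dimension at most $n+4$, then $ko_n(B\pi)\to KO_n(B\pi)$ is injective, because the cofibre of $ko\to KO$ has homotopy only in degrees $\leq-4$. Since $\pi$ is torsion-free, \cite[Thm.~1.3]{mwxyz} gives $e_n^+=0$. So the conjecture holds in this case as well.
\end{rem}

\end{document}
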